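# Simultaneous conjugacy and primitivity in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide simultaneous conjugacy of two transitive $d$-tuples in $S_n$ deterministically in time $O(dn+n\log^2 n)$. For fixed $d$, the previous bound was $O(n^2/\log n)$. For arbitrary tuples we obtain deterministic time $O(dn+n^{3/2}\log^2 n)$ and randomized time $O(dn+n\log^5 n)$. This answers a question of Brodnik, Malnič and Požar, and refutes a conjecture of Kawarabayashi, Mohar, Nedela and Zeman on map isomorphism.

The randomized algorithm rests on a general theorem. Any $d$ generators of a group acting transitively on $N$ points can be turned into expanding generators for that action with $O(d\log N+\log^5N)$ group operations, whatever the order of the group. As a second application, we give a Las Vegas primitivity test that runs in nearly linear time for all permutation groups. The previous general bound was quadratic and dates from 1975.

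## 1. Introduction

Tuples $a,a'\in S_n^d$ are *conjugate* if some $\tau\in S_n$ satisfies $a'_i=\tau^{-1}a_i\tau$ for all $i$. We call a tuple transitive, or regular, if the group it generates is.

### Previous results

**Conjugacy.** Fontet [13] and Hoffmann [14] solved the problem in time $O(dn^2)$. Brodnik, Malnič and Požar [10] showed that a faster algorithm claimed by Sridhar is incorrect, and solved the transitive case in time $O(n^2\log d/\log n+dn\log n)$. In [11] they gave the bound $o(n^2)$ for arbitrary tuples with $d$ fixed, and asked whether $O(n^{2-\varepsilon})$ is possible. Požar [16] obtained faster algorithms under extra hypotheses, such as a shallow Schreier tree or a small base. Kawarabayashi, Mohar, Nedela and Zeman [15, §1] conjectured that no $O(n^{2-\varepsilon})$ algorithm exists even for a special case, isomorphism of maps of unrestricted genus.

**Primitivity.** Atkinson's test [1] takes time $O(dn^2)$. Beals [8] and Schönert and Seress [18] achieved $O(n\log^3|G|+dn\log|G|)$, which is nearly linear for small-base groups. In 2025 Beals [9] extended nearly linear time to further groups. He records that Atkinson's algorithm remains the fastest known for arbitrary groups.

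**Random elements.** Babai [4] generates nearly uniform elements of $G$ with a number of operations polynomial in $\log|G|$; see Dixon [12] for an improvement. It is also known that $O(\log n)$ uniform elements make a transitive action on $n$ points into an expander [3, 17]. However, $\log|G|$ can have order $n\log n$, so these results do not give nearly linear algorithms in general.

### New results

**Theorem 1.** Let $a,a'\in S_n^d$, and let $r$ be the number of orbits of $\langle a\rangle$. A deterministic algorithm decides whether $a$ and $a'$ are conjugate, finds a conjugating permutation if they are, and finds generators of the centralizer of $a$ in $S_n$, in time
$$O\big(dn+\min(r,\sqrt n)\,n\log^2 n\big).$$

Centralizer generators are listed on their supports. For transitive tuples the bound is $O(dn+n\log^2n)$, which is linear in the input size once $d\ge\log^2n$.

A map on a closed surface is a transitive triple of permutations of its flags. Map isomorphism is conjugacy of triples, and the automorphism group is the centralizer [15, §2]. So both problems take time $O(n\log^2n)$ for maps with $n$ flags, independently of the genus. **The conjecture of [15] is therefore false.**

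A *program* means a straight-line program of group multiplications and inversions. For a finitely supported distribution $\nu$ on a group, the *lazy $\nu$-walk* is $w_t=z_1\cdots z_t$, with independent steps $z_i$. Each step draws $g\sim\nu$ and equals $1$, $g$, $g^{-1}$ with probabilities $\frac12,\frac14,\frac14$. We identify a list with the uniform distribution on its entries.

**Theorem 2.** Let $d\ge1$, $N\ge2$, $0<\delta<\frac12$ and $L=\log(N/\delta)$. One can sample a program with $d$ inputs, $O(L)$ outputs and $O(dL+L^5)$ operations that has the following property. Let $G=\langle g_1,\dots,g_d\rangle$ be any group acting transitively on at most $N$ points. With probability at least $1-\delta$, the lazy walk on these points defined by the outputs has spectral gap at least $2^{-11}$. The distribution of the program depends only on $d,N,\delta$.

A *canonical form* maps each tuple to a conjugate tuple and is constant on conjugacy classes.

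**Theorem 3.** Fix $c>0$. There are canonical forms $K_\rho$ on $S_n^d$, indexed by a random seed $\rho$, and an algorithm with the following properties. Given any $a\in S_n^d$, it outputs a conjugate of $a$ and a conjugating permutation in expected time $O(dn+n\log^5n)$. The output is $K_\rho(a)$ with probability at least $1-n^{-c}$. Probability and expectation are over $\rho$ and the algorithm's own coins.

Running this algorithm on two tuples with the same seed decides conjugacy of arbitrary tuples in nearly linear time, with one-sided error.

**Theorem 4.** Let $G\le S_n$ be transitive and given by $d$ generators. A Las Vegas algorithm decides whether $G$ is primitive, and finds a minimal block if it is not, in expected time $O(dn\log n+n\log^5n)$. For fixed $t$ and $c$, the orbits of a point stabilizer can be found, and $t$-transitivity decided, in the same time with error probability at most $n^{-c}$.

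No proof uses the classification of finite simple groups.

**Conventions.** We use a word RAM with $\Theta(\log(dn))$-bit words and access to random words. Permutations are arrays and act on the right. Logarithms are binary, and $n\ge2$. We use two standard facts: the centralizer of a transitive group is semiregular, and it is transitive exactly when the group is regular.

## 2. Deterministic conjugacy testing

A *witness* for a tuple $p$ is an element of $\langle p\rangle$ that fixes some but not all points. A transitive tuple has a witness exactly when it is not regular.

As in [10], we use fixed points of witnesses to halve a set of candidate points. In [10] the witnesses can be words of linear length. We will instead contract the input onto the candidate set after each halving. Then any witness for the contracted tuple makes progress, and one of them has a short program.

**Lemma 2.1.** Let $\Gamma=\langle\sigma_1,\dots,\sigma_k\rangle$ be semiregular on $m$ points. After $O((k+1)m)$ preprocessing time, one can test in time $O(m)$ whether a given permutation $g$ centralizes $\Gamma$.

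*Proof.* A spanning tree of one orbit enumerates $\Gamma$ so that each nonidentity element is an earlier element times some $\sigma_j$. Hence for any point $x$ we can list $(x^\gamma)_{\gamma\in\Gamma}$ in time $O(|\Gamma|)$.

For one $x$ in each orbit, compute the lists for $x$ and $x^g$, and check that $x^{\gamma g}=x^{g\gamma}$ for all $\gamma$. This condition is necessary. It is also sufficient, since for $y=x^\gamma$ and $\gamma'\in\Gamma$ it gives $y^{\gamma'g}=x^{g\gamma\gamma'}=y^{g\gamma'}$. ∎

The next proof uses the cubes of Babai and Szemerédi [7], in the algorithmic form of [6]. The alternative of doubling an image set or finding a stabilizer element also appears in [9].

**Lemma 2.2.** Let $p$ be a transitive $e$-tuple on a set $B$ of size $b$. In deterministic time $O(eb+b\log^2b)$ one can either

- find a program of length $O(\log^2b)$ that computes a witness, or
- determine that $p$ is regular and find at most $\log b$ generators of its centralizer.

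*Proof.* Fix $v\in B$ and a spanning tree of arcs $x\to x^{p_i}$ directed away from $v$. We maintain tabulated elements $g_1,\dots,g_k\in\langle p\rangle$, starting with $k=0$. Put
$$C=\{g_1^{\epsilon_1}\cdots g_k^{\epsilon_k}:\epsilon_i\in\{0,1\}\}.$$
The invariant is that these $2^k$ products send $v$ to distinct points. In particular $k\le\log b$.

Compute $D=v^{C^{-1}C}$ by starting from $\{v\}$ and successively adjoining the images under $g_k^{-1},\dots,g_1^{-1},g_1,\dots,g_k$. Recording first discoveries gives a tree on $D$. Its paths are words $u_x$ of length at most $2k$ with $v^{u_x}=x$.

*Case $D\ne B$.* Some arc $x\to x^{p_i}$ of the fixed spanning tree leaves $D$. Tabulate $g=u_xp_i$. Since $v^g\notin D$, we have $g\notin C^{-1}C$. If $v^{cg}=v^{c'}$ for some $c,c'\in C$, then $cgc'^{-1}$ fixes $v$ and is not the identity, so it is a witness. Otherwise set $g_{k+1}=g$ and repeat. Each round takes time $O((k+1)b)$ and adds $O(k+1)$ instructions to the program.

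*Case $D=B$.* Now $K=\langle g_1,\dots,g_k\rangle$ is transitive. For each $j$, tabulate the map $\sigma_j:x\mapsto v^{g_ju_x}$ along the tree on $D$. Check in time $O(k^2b)$ whether every $\sigma_j$ commutes with every $g_i$. If this fails at $x$, put $y=x^{g_i}$. Then $u_xg_iu_y^{-1}$ fixes $v$ and moves $v^{g_j}$, so it is a witness.

Otherwise each $\sigma_j$ commutes with the transitive group $K$, and hence is a permutation. The group $\Gamma=\langle\sigma_1,\dots,\sigma_k\rangle$ is semiregular. For $\gamma\in\Gamma$ we have $v^{\gamma g_j}=v^{g_j\gamma}=v^{\sigma_j\gamma}$. So $v^\Gamma$ is $K$-invariant, and $\Gamma$ is transitive.

Test each $p_i$ against $\Gamma$ by Lemma 2.1. If all pass, then $p$ is regular with centralizer $\Gamma$. If $p_i$ fails, then $p_i\notin K$, and $p_iu_y^{-1}$ with $y=v^{p_i}$ is a witness. ∎

We now separate the main algorithm from the choice of witnesses. A *request* is a non-regular transitive $e$-tuple on $b$ points. An *answer* is a program computing a witness for it, together with the program's value.

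**Proposition 2.3.** There is a deterministic algorithm, making requests, that takes a transitive $d$-tuple $a$ on $m$ points and returns generators of its centralizer and a numbering of the points. Call the renumbered tuple the *code*. The following hold.

1. Apart from answering requests, the time is $O(dm+m\log^2m)$.
2. Every request has $b\le m$ and $eb\le3m\log m$. The size $b$ at least halves from one request to the next.
3. If conjugate requests always receive the same program, then conjugate inputs receive the same code.

*Proof.* Assume $m\ge2$.

**A sparse graph.** Let $Y$ contain the arc $x\to x^{a_i}$, labelled $i$, exactly when its ends lie in different orbits of $\langle a_1,\dots,a_{i-1}\rangle$. By induction, the components formed by labels at most $i$ are the orbits of $\langle a_1,\dots,a_i\rangle$. So $Y$ is connected.

Charge each arc to an end whose previous orbit is no larger than that of the other end. A point is charged at most twice per label, and only for labels at which its orbit at least doubles. So $Y$ has at most $2m\log m$ arcs. It can be built in time $O(dm+m\log m)$ by relabelling the smaller orbit at each merge.

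Order the arcs at each vertex by label and then by direction. Let $\operatorname{Aut}Y$ be the group of automorphisms preserving labels and directions. It is semiregular, because $Y$ is connected and a vertex has at most one arc of each label and direction.

We maintain a nonempty set $B$ of points, initially all of them. To *split by* a nonempty proper subset $B'\subset B$ means to replace $B$ by the smaller of $B'$ and $B\setminus B'$, taking $B'$ in a tie, and to return to Step 1.

**Step 1.** Compute undirected distances from $B$ in $Y$. Attach each vertex outside $B$ to a parent by its first arc that leads closer to $B$. This gives a forest with root set $B$. Number each tree in preorder, using the order of the arcs at each parent. Write $(x,j)$ for vertex number $j$ of the tree rooted at $x$.

The *type* of $x\in B$ is a list of quadruples $(j,i,\pm,j')$. For each $j$ in turn, and each arc at $(x,j)$ in order, it records $j$, the label, the direction, and the second coordinate of the other end. If the types are not all equal, split by the set of roots of lexicographically least type.

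**Step 2.** Now all types are equal, so all trees have the same size. For each entry $(j,i,+,j')$ of the common type, define $p_{j,i}:B\to B$ by the rule that the arc labelled $i$ leaving $(x,j)$ ends at $(x^{p_{j,i}},j')$. This map is injective, hence a permutation.

The resulting tuple $p$ is transitive because $Y$ is connected. Its length times $|B|$ is the number of arcs of $Y$. Apply Lemma 2.2 to $p$. If $p$ is not regular, request a witness and split by its set of fixed points.

**Step 3.** Now $p$ is regular. Each $\sigma$ centralizing $p$ extends to the automorphism $(x,j)\mapsto(x^\sigma,j)$ of $Y$. Extending the generators from Lemma 2.2 gives a group $\Gamma\le\operatorname{Aut}Y$ that has $B$ as an orbit.

Using Lemma 2.1, test in order those $a_i$ that have not passed an earlier test. At the first $a_i$ that does not centralize $\Gamma$, add all $m$ arcs $x\to x^{a_i}$ to $Y$ with the new label $d+i$, and return to Step 1. If all pass, return $\Gamma$, and number the points by breadth-first search from any $v\in B$, using $a_1,\dots,a_d$ in order.

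**Correctness.** Throughout, $\operatorname{Aut}Y$ contains the centralizer of $a$, and it never grows. Also, $B$ is always $\operatorname{Aut}Y$-invariant. Indeed, an automorphism preserving $B$ preserves the forest, the second coordinates and the types. In Step 2 its restriction to $B$ centralizes $p$, so it preserves the fixed set of any witness.

In Step 3, semiregularity gives $|\operatorname{Aut}Y|\le|B|=|\Gamma|$, so $\Gamma=\operatorname{Aut}Y$. Earlier passed tests therefore remain valid. At termination $\Gamma$ is the centralizer of $a$, and $B$ is one of its orbits. So the code does not depend on the choice of $v$.

Consider runs on two tuples conjugate by $\tau$, under the hypothesis of (3). The forest, the types and $p$ are defined without using the names of points. The tests in Step 3 depend only on the group $\operatorname{Aut}Y$. By induction, $\tau$ carries $(Y,B)$ in the first run to $(Y,B)$ in the second at every stage. This proves (3).

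**Time.** There are at most $\log m$ splits. Adding arcs makes $|\operatorname{Aut}Y|<|B|$, so the next pass cannot reach Step 3 and must split. Hence there are at most $2\log m+1$ passes, and $Y$ never has more than $3m\log m$ arcs. This gives (2).

Apart from the tests of the $a_i$, a pass takes time $O(m\log m+|B|\log^2m)$. The sizes $|B|$ sum to at most $4m$ over all passes. There are at most $d+\log m$ tests, each taking time $O(m)$. This proves (1). ∎

**Proof of Theorem 1.** Reject if the two tuples have different numbers of orbits. Otherwise apply Proposition 2.3 to every orbit of both. We use two rules for answering requests.

*List rule.* For each pair $(e,b)$ keep a list of programs, initially empty and shared among the orbits. Answer with the first listed program whose value is a witness. If there is none, append and use the program from Lemma 2.2.

Lists grow only at the end, so conjugate requests get the same program. Each orbit adds at most one program to each list. If $q$ orbits use this rule, a request costs $O(eb+qb\log^2n)$. The requests of an orbit of size $m$ then cost $O(qm\log^2n)$ in total.

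*Exhaustive rule.* Renumber the request by breadth-first search from each of its $b$ points. Apply Lemma 2.2 to the lexicographically least result. Conjugate requests again get the same program. A request costs $O(eb^2+b\log^2b)$, so the requests of an orbit of size $m$ cost $O(m^2\log m)$ in total.

If $r\le\sqrt n$, use the list rule for all orbits. Otherwise use it for the at most $2\sqrt n$ orbits larger than $\sqrt n$, and use the exhaustive rule for the rest. In both cases the total time is as stated, and two orbits have equal codes exactly when the tuples restricted to them are conjugate.

Sort the codes by radix sorting for strings, in time $O(dn)$. The tuples are conjugate exactly when their sorted lists agree, and the numberings then give a conjugating permutation. The centralizer of $a$ is generated by the centralizers on its orbits, together with the swaps of consecutive orbits having equal codes. ∎

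## 3. Expanding generators from short programs

We now prove Theorem 2. Let $G$ act transitively on $\Omega$, where $|\Omega|=n\le N$. For $A\subseteq\Omega$ and $g\in G$, put $|g|_A=|A\triangle A^g|$. Then
$$|g^{-1}|_A=|g|_A,\qquad |gh|_A\le|g|_A+|h|_A,$$
$$|g|_{A\triangle A'}\le|g|_A+|g|_{A'},\qquad |g|_A\le|g|_{A'}+2|A\triangle A'|.\tag{1}$$
For a list $S$ and a distribution $\nu$, write
$$\partial_S(A)=\max_{g\in S}|g|_A,\qquad \beta_\nu(A)=\mathbb E_{g\sim\nu}|g|_A.$$
Thus $\beta_S\le\partial_S\le|S|\,\beta_S$.

The idea is to raise the size of the sets that expand, one factor of two at a time. Suppose small sets already expand, and $T$ is nearly invariant. We show that adjoining one short random word doubles, with constant probability, the least boundary among all sets near $T$. That boundary is an integer between $1$ and $n$, so it can double only $\log n$ times. This is why $|G|$ does not appear in the bound.

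### Two facts about lazy walks

The first is a form of the level-set argument behind Cheeger's inequality.

**Lemma 3.1.** Let $w_t$ be the lazy $\nu$-walk and put $y_t=\mathbb E|w_t|_A$. Then $y_t$ is nondecreasing in $t$. For every $\ell\ge1$ there is a set $A'$ with
$$|A\triangle A'|\le3y_\ell,\qquad \beta_\nu(A')\le12y_\ell/\sqrt\ell.$$

*Proof.* The transition matrix $M$ on $\Omega$ is symmetric, with eigenvalues in $[0,1]$. With $f=1_A$ we have $y_t=2\langle f,(I-M^t)f\rangle$, which is nondecreasing.

Put $y=y_\ell$ and $h=M^\ell f$. Then $\|h-f\|_1=y$ and $\beta_\nu(A)=2y_1\le2y$. Give each pair $(x,g)\in\Omega\times G$ the weight $\nu(g)$. Since $\ell\lambda^{2\ell}(1-\lambda)\le1-\lambda^\ell$ on $[0,1]$,
$$\sum_{x,g}\nu(g)\big(h(x)-h(x^g)\big)^2=4\langle h,(I-M)h\rangle\le 2y/\ell.$$

The set $Z=\{x:|h(x)-f(x)|\ge\frac13\}$ has size at most $3y$. For $\frac13<u<\frac23$, the set $A_u=\{x:h(x)>u\}$ agrees with $A$ outside $Z$.

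Let $Q$ consist of the pairs $(x,g)$ such that $x\in Z$, or $x^g\in Z$, or $A$ separates $x$ from $x^g$. Its weight is at most $6y+2y=8y$. It contains every pair separated by some $A_u$. By Cauchy–Schwarz,
$$\int_{1/3}^{2/3}\beta_\nu(A_u)\,du\le\sum_{(x,g)\in Q}\nu(g)\,|h(x)-h(x^g)|\le\sqrt{8y\cdot 2y/\ell}=\frac{4y}{\sqrt\ell}.$$
So some $A_u$ is as required. ∎

The second fact turns a large mean into a constant probability. It is a stopping-time argument of the Ottaviani and Hoffmann-Jørgensen type.

**Lemma 3.2.** Let $w_t$ be the lazy $S$-walk. Suppose $c=\partial_S(A)>0$ and $\mathbb E|w_\ell|_A\ge202c$. If $U$ is independent of the walk and uniform in $\{0,\dots,2\ell-1\}$, then
$$\Pr[\,|w_U|_A\ge50c\,]\ge\tfrac18.$$

*Proof.* Let $\theta$ be the first time $t$ with $|w_t|_A\ge100c$. One step changes $|w_t|_A$ by at most $c$, so
$$|w_\ell|_A\le101c+1_{\theta\le\ell}\,|w_\theta^{-1}w_\ell|_A.$$
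Independence of the increments and monotonicity of $y_t$ give $y_\ell\le101c+\Pr[\theta\le\ell]\,y_\ell$. Hence $\Pr[\theta\le\ell]\ge\frac12$.

Put $\pi_t=\Pr[\,|w_t|_A\ge50c\,]$, and let $\ell\le t<2\ell$. If $\theta=i\le\ell$, then $|w_t|_A\ge50c$ or $|w_i^{-1}w_t|_A\ge50c$. Therefore
$$\tfrac12\le\pi_t+\sum_{i\le\ell}\Pr[\theta=i]\,\pi_{t-i}.$$
Summing over these $t$ gives $\ell/2\le2\sum_{u<2\ell}\pi_u$, as required. ∎

### The main lemma

Given a list $S_0$, put $R=\lceil16\log N\rceil$, $k=|S_0|+R$ and $\ell=(2500k)^2$. Define a random element as follows.

> **Sample$(S_0)$.** For $j=0,\dots,R-1$, form $S_{j+1}$ by appending to $S_j$ the endpoint of a lazy $S_j$-walk whose length is uniform in $\{0,\dots,2\ell-1\}$. Return the endpoint of a lazy $S_R$-walk of length $\ell$.

**Lemma 3.3.** Let $s>0$. Suppose $\langle S_0\rangle$ is transitive and
$$\partial_{S_0}(D)\ge|D|/8\quad\text{whenever }|D|\le\min(s,n/2).\tag2$$
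Let $\nu$ be the distribution of Sample$(S_0)$, and put $\kappa=1/28000$. Then for every $T\subseteq\Omega$,
$$\beta_\nu(T)\ge\kappa\min(|T|,\,n-|T|,\,s).$$

*Proof.* Put $\sigma=\min(|T|,n-|T|,s)$ and $\eta=1/2000$. We may assume $\sigma>0$. Write $\partial_j=\partial_{S_j}$. Inequality (2) holds for every $\partial_j$, and applies to all sets of size at most $\sigma$.

Call a set $A$ *near* if $|A\triangle T|\le\sigma/2$, and define
$$c_j=\min\{\partial_j(A):A\text{ is near}\}.$$
A near set is neither empty nor all of $\Omega$. By transitivity,
$$1\le c_0\le c_1\le\dots\le c_R\le n.$$

**Claim.** Condition on $S_0,\dots,S_j$. If $\partial_j(T)\le\eta\sigma$, then $c_{j+1}\ge2c_j$ with probability at least $\frac18$.

Choose a near set $A$ attaining $c=c_j$. Since $T$ is near, $c\le\eta\sigma$. By (1) and (2),
$$|A\triangle T|\le8\,\partial_j(A\triangle T)\le16\eta\sigma.$$

Let $y=\mathbb E|w_\ell|_A$ for the lazy $S_j$-walk, and suppose $y<202c$. The set $A'$ given by Lemma 3.1 then satisfies
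$$|A'\triangle T|\le606c+16\eta\sigma\le622\eta\sigma<\sigma/2,$$
$$\partial_j(A')\le k\cdot12\cdot202c/\sqrt\ell<c.$$
This contradicts the minimality of $c$. So $y\ge202c$. By Lemma 3.2, with probability at least $\frac18$ the appended element $w$ has $|w|_A\ge50c$.

Suppose that this happens, and that some near set $A''$ has $\partial_{j+1}(A'')<2c$. Since $|A\triangle A''|\le\sigma$, inequality (2) gives
$$|A\triangle A''|\le8\big(\partial_j(A)+\partial_j(A'')\big)<24c.$$
By (1), $|w|_A\le|w|_{A''}+2|A\triangle A''|<50c$, a contradiction. This proves the claim.

The sequence $c_j$ doubles at most $\log N$ times. By the claim, the expected number of $j<R$ with $\partial_j(T)\le\eta\sigma$ is at most $8\log N$. If $\partial_R(T)\le\eta\sigma$, then all $R$ indices have this property. Markov's inequality therefore gives
$$\Pr[\partial_R(T)>\eta\sigma]\ge\tfrac12.$$

Finally, fix $S_R$ and let $y=\mathbb E|w_\ell|_T$ for the lazy $S_R$-walk. Lemma 3.1 and (1) give
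$$\partial_R(T)\le 12ky/\sqrt\ell+6y\le7y.$$
Averaging over $S_R$ gives $\beta_\nu(T)\ge\eta\sigma/14=\kappa\sigma$. ∎

### Proof of Theorem 2

We first record a standard orbit-merging argument; see [5].

**Lemma 3.4.** Let a group $H$ act on at most $N$ points. Let $h$ be a random element of $H$ such that $\Pr[O^h\ne O]\ge\frac13$ for every nonempty subset $O$ of an orbit that contains at most half of that orbit. Then $O(\log(N/\delta))$ independent copies of $h$ generate a subgroup with the same orbits as $H$, with probability at least $1-\delta$.

*Proof.* Suppose the subgroup generated so far has $X$ more orbits than $H$. At least $X$ of its orbits occupy at most half of their $H$-orbit. The next element merges each of these with another orbit with probability at least $\frac13$. The number of orbits falls by at least half the number of orbits that merge. So the expected excess after this step is at most $5X/6$. Iterate and apply Markov's inequality. ∎

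Consider a random subproduct $g_1^{\epsilon_1}\cdots g_d^{\epsilon_d}$, with independent uniform $\epsilon_i\in\{0,1\}$. It lies outside any given proper subgroup with probability at least $\frac12$ [5]. To see this, condition on all exponents except that of the last generator outside the subgroup.

Apply this to setwise stabilizers. By Lemma 3.4, a list $S_*$ of $O(L)$ random subproducts generates a transitive group with probability at least $1-\delta/2$. It costs $O(dL)$ operations. Assume from now on that $\langle S_*\rangle$ is transitive.

Call a list $S$ *$s$-expanding* if $\beta_S(A)\ge|A|/8$ whenever $|A|\le\min(s,n/2)$. The list $S_*$ is vacuously $\frac12$-expanding. We show how to pass from an $s$-expanding list $S$ to a $2s$-expanding one.

Let $S_0$ be the concatenation of $S$ and $S_*$. It satisfies the hypotheses of Lemma 3.3. Let $\nu$ be the distribution of Sample$(S_0)$. Let $\mu$ be the distribution of the endpoint of a lazy $\nu$-walk of the constant length $\ell_0=(5/\kappa)^2$. Each step of this walk uses an independent run of Sample$(S_0)$. We claim that
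$$\beta_\mu(A)\ge|A|/6\quad\text{whenever }|A|\le\min(2s,n/2).\tag3$$

If (3) fails for $A$, then Lemma 3.1 gives a set $A'$ with $|A\triangle A'|\le|A|/2$ and
$$\beta_\nu(A')\le2|A|/\sqrt{\ell_0}<\kappa|A|/2.$$
But $|A'|$, $n-|A'|$ and $s$ are all at least $|A|/2$. This contradicts Lemma 3.3 and proves (3).

Let $S'$ consist of $q$ independent samples from $\mu$. We use the matrix Hoeffding inequality [20, Theorem 1.3]: independent symmetric $n\times n$ matrices $X_i$ with mean zero and operator norm at most $2$ satisfy
$$\Pr\Big[\,\Big\|\frac1q\sum_{i=1}^qX_i\Big\|\ge\epsilon\Big]\le2n\exp(-q\epsilon^2/32).$$

Let $Q_g$ be the average of the permutation matrices of $g$ and $g^{-1}$, so that $|g|_A=2\langle1_A,(I-Q_g)1_A\rangle$. Apply the inequality to the matrices $Q_g-\mathbb E_\mu Q_g$, with $\epsilon=1/48$ and a suitable $q=O(L)$. Except with probability $\delta/(2N)$, all sets $A$ simultaneously satisfy
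$$\beta_{S'}(A)\ge\beta_\mu(A)-|A|/24.$$
By (3), $S'$ is then $2s$-expanding.

After $\lceil\log N\rceil$ such stages, with total failure probability at most $\delta$, we have a list $S$ with $\beta_S(A)\ge|A|/8$ whenever $|A|\le n/2$. Its lazy walk has
$$\langle1_A,(I-M)1_A\rangle=\beta_S(A)/4\ge|A|/32,$$
so its conductance $\Phi$ is at least $1/32$. Cheeger's inequality [19] bounds the spectral gap below by $\Phi^2/2\ge2^{-11}$.

All lists have length $O(L)$. One run of Sample therefore uses $O(R\ell)=O(L^3)$ operations, and one stage uses $O(L^4)$. The total is $O(dL+L^5)$. The construction never inspects the group or the action. ∎

**Corollary 3.5.** Fix $t\ge1$ and $C\ge4$. Let $G$ be a permutation group on a set $B$ of size $b\le n$, given by $e$ generators. In expected time $O(eb\log n+b\log^5n)$ we can tabulate a list $S$ of $O(\log n)$ elements of $G$ and their inverses. With probability at least $1-n^{-C}$, the endpoint $w$ of a lazy $S$-walk of a suitable length $O(\log n)$ satisfies:

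> **(M)** For every $x\in B^t$, the distribution of $x^w$ is within total variation distance $n^{-C}$ of the uniform distribution on $x^G$.

The distribution of the program for $S$, and the length of the walk, depend only on $e,n,t,C$.

*Proof.* Apply Theorem 2 with $N=n^t$ and $\delta=n^{-C-t}$, and take a union bound over the orbits on $B^t$. After $j$ steps the variation distance is at most $\sqrt N(1-2^{-11})^j$. The program need only be evaluated on $B$, at cost $O(b)$ per operation. ∎

## 4. Canonical forms: proof of Theorem 3

We need a fast rule for answering requests that does not depend on the names of the points. Random elements need not often be witnesses. We will see, however, that when witnesses are rare they have many fixed points, and so can be detected by sampling.

Put $C=c+4$ and $J=\lceil3C\ln n\rceil$.

**The seed.** The seed $\rho$ is a table with an independent entry for each pair $(e,b)$. The entry consists of a random program from Corollary 3.5 with $t=2$, and $Jb$ independent lazy-walk words $w_1,\dots,w_{Jb}$ in its outputs. Each word has the length specified in the corollary. Entries are generated when first needed and then stored.

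**The canonical form.** Given a request, let $F(w)$ be the number of fixed points of $w$ if $w\ne1$, and put $F(1)=0$. Call $w_i$ *good* if $JF(w_i)\ge i$. A good word is a witness.

The *ideal rule* answers with the first good word. If there is none, it uses the exhaustive rule of Section 2. For every seed, this rule gives the same program to conjugate requests.

Define $K_\rho(a)$ by applying Proposition 2.3 with the ideal rule to each orbit, sorting the codes, and placing them on consecutive intervals of points. By Proposition 2.3(3), this is a canonical form.

**A good word usually exists.** Within one orbit, the sizes of the requests strictly decrease. So each request is independent of the seed entry it uses. Fix a request generating a group $G$ on $B$, and condition on a list $S$ satisfying (M).

Since $G$ is transitive and not regular, for each $x\in B$ there is a point $y$ moved by $G_x$. A uniform element of $(x,y)^G$ has the form $(x,y')$ with $y'\ne y$ with probability at least $1/(2b)$. As $n^{-C}\le1/(6b)$, property (M) gives
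$$\Pr[x^w=x,\ w\ne1]\ge\frac1{3b},\qquad \Pr[w=1]\le\Pr[x^w=x]\le\frac2b.$$
Summing the first inequality over $x$ gives $\mathbb EF\ge\frac13$. Put
$$\lambda_i=\sum_{1\le j<i}\Pr[JF\ge j]=\mathbb E\min(JF,\,i-1).$$
The probability that no word before $w_i$ is good is at most $\exp(-\lambda_i)$. Since $\lambda_{Jb+1}=J\,\mathbb EF\ge J/3$, a good word exists except with probability $n^{-C}$.

**Finding the first good word.** Tabulate $S$. For $i=1,\dots,Jb$ in turn, evaluate $w_i$ at
$$s_i=\lceil J^2b/i\rceil\le2J^2b/i$$
independent uniform points, chosen with the algorithm's own coins. If any of them is fixed, tabulate $w_i$, and return it if it is good. If nothing is returned, answer by Lemma 2.2.

The first good word, say $w_i$, is missed with probability at most
$$\exp\big(-s_i\cdot i/(Jb)\big)\le\exp(-J)\le n^{-C}.$$
Including the possible failure of (M), a request deviates from the ideal rule with probability at most $3n^{-C}$. There are at most $n$ requests. So the algorithm outputs $K_\rho(a)$ except with probability $3n^{1-C}\le n^{-c}$. Every answer is a witness, so the output is always a conjugate of $a$.

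**Time.** The point evaluations cost $O(\log n\cdot\sum_is_i)=O(b\log^4n)$. Each full tabulation costs $O(b\log n)$.

Under (M), the expected number of identity words is at most $2J$. Now consider the event that no word before $w_i$ is good, and that $w_i$ is tabulated although it is neither good nor the identity. Its probability is at most
$$\exp(-\lambda_i)\,\frac{s_i}{b}\,\mathbb E\big[F\,1_{JF<i}\big]\le\frac{2J}{i}\,\lambda_i\exp(-\lambda_i)\le\frac Ji.$$
So the expected number of tabulations up to the first good word, or to the end if there is none, is $O(\log^2n)$.

If (M) fails or the first good word is missed, there are still at most $Jb$ tabulations. These events have probability at most $2n^{-C}$, so they do not affect the bound.

A request thus takes expected time $O(eb\log n+b\log^5n)$. By Proposition 2.3, an orbit of size $m$ takes expected time $O(dm+m\log^5n)$. Summing over the orbits proves Theorem 3. ∎

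## 5. Primitivity: proof of Theorem 4

Let $G$ be transitive on $\Omega$, with $|\Omega|=n$, and fix $v\in\Omega$.

### Orbits of the stabilizer

Apply Corollary 3.5 with a fixed $t\ge2$ and a sufficiently large constant $C$. Suppose (M) holds. Then $v^w$ takes every value with positive probability. Breadth-first search therefore gives words $u_x$ of length $O(\log n)$ in $S\cup S^{-1}$ with $v^{u_x}=x$.

Draw $w$, put $y=v^w$, and let $h=wu_y^{-1}\in G_v$. Fix $z\in\Omega^{t-1}$. The map $(y,z')\mapsto(z')^{u_y^{-1}}$ sends the uniform distribution on $(v,z)^G$ to the uniform distribution on $z^{G_v}$. So $z^h$ is within $n^{-C}$ of uniform on $z^{G_v}$.

Lemma 3.4 therefore applies to $G_v$ acting on $\Omega^{t-1}$. With failure probability at most $n^{-C}$, some $O(\log n)$ copies of $h$ generate a subgroup $H\le G_v$ with the same orbits as $G_v$ on $\Omega^{t-1}$. Tabulating them takes time $O(n\log^2n)$.

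With $t=2$ this gives the orbits of $G_v$ on $\Omega$. In general, a group is $t$-transitive exactly when it is transitive and its stabilizer of $v$ is $(t-1)$-transitive on the other points. The latter condition depends only on the orbits on $\Omega^{t-1}$. So we can test it recursively on $H$, with a bounded number of recursive calls.

### Finding a minimal block

This step follows the approach of Schönert and Seress [18]. Use $H$ and the words $u_x$ from the case $t=2$. Restart if the breadth-first search did not reach every point within the prescribed depth.

For $x\ne v$, let $\Delta(x)$ be the smallest block containing $v$ and $x$, where $\Omega$ counts as a block. By the standard correspondence between blocks and overgroups of $G_v$,
$$\Delta(x)=v^{\langle G_v,u_x\rangle}.$$
Put $\Delta_H(x)=v^{\langle H,u_x\rangle}$. Then $\Delta_H(x)\subseteq\Delta(x)$ always, with equality if $H$ and $G_v$ have the same orbits on $\Omega$. Also, if $y\in\Delta(x)$ and $y\ne v$, then $\Delta(y)\subseteq\Delta(x)$.

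We maintain a partition of $\Omega\setminus\{v\}$ into classes. Each class $P$ has a *leader* $z\in P$ such that
$$z\in\Delta(x)\quad\text{for all }x\in P.\tag4$$
Start with the $H$-orbits and arbitrary leaders. Then (4) holds because each $\Delta(x)$ is $G_v$-invariant.

Take a smallest class $P$, with leader $z$. Explore $\Delta_H(z)$ from $v$, using the generators of $H$ and the word $u_z$. Stop as soon as a point $y\notin P\cup\{v\}$ appears. This takes time $O(|P|\log n)$.

*If such a point $y$ appears,* merge $P$ into the class of $y$, keeping the leader $z'$ of that class, and repeat. Condition (4) persists, because for $x\in P$,
$$z'\in\Delta(y)\subseteq\Delta(z)\subseteq\Delta(x).$$
Each merge at least doubles the size of the class of every point of $P$. So all explorations together take time $O(n\log^2n)$.

*If no such point appears,* then $\Delta_H(z)\subseteq P\cup\{v\}$. Compute $\Delta(z)$ from the original generators. The algorithm of [2] finds the smallest block containing a given pair in time $O(dn\log n)$. If $\Delta(z)\ne\Delta_H(z)$, restart the whole procedure with fresh randomness.

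Otherwise, by (4), every $x\in\Delta(z)\setminus\{v\}$ has $\Delta(x)=\Delta(z)$. So $\Delta(z)$ is minimal among blocks with more than one point. The group is primitive exactly when $\Delta(z)=\Omega$.

This conclusion is correct whatever the random choices were. A restart occurs only if (M) fails or $H$ has the wrong orbits, which has probability at most $2n^{-C}<\frac12$. Each attempt takes expected time $O(dn\log n+n\log^5n)$. This proves Theorem 4. ∎

## 6. What remains open

The nearly linear bounds for primitivity and for tuples with many orbits use randomness, and we do not know deterministic algorithms with these bounds. We also do not know whether conjugacy can be decided in time $O(n)$ for fixed $d$. The constants in Theorem 2 are very large and we have not tried to optimize them. Theorem 1 does not depend on them.
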